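\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}

\title[Stability of Diophantine elliptic equilibria]{On the Lyapunov stability of Diophantine elliptic equilibria of polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Diophantine vector $\omega\in\R^d$ is the frequency of a Lyapunov unstable elliptic equilibrium of a polynomial Hamiltonian if and only if $d\geq3$ and $\omega$ has entries of both signs. The unstable Hamiltonians are explicit, and cubic when $d\geq5$. In two degrees of freedom we show that every real-analytic Diophantine elliptic equilibrium is stable, with no twist assumption.
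\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A basic problem of Hamiltonian dynamics is to decide when the linear stability of an elliptic equilibrium forces its Lyapunov stability. It does if the frequencies $\omega_1,\dots,\omega_d$ share one sign, since the energy is then a Lyapunov function. For resonant frequencies it need not, and algebraic counterexamples go back to Levi-Civita and Cherry (see \cite[\S31]{SM}).

For non-resonant frequencies, the Birkhoff normal form provides a positive definite formal first integral, so no finite jet of the Hamiltonian can force instability. If $\omega$ is Diophantine, nearby orbits are confined for exponentially long times \cite{GDFGS}. Instability is nevertheless possible. Smooth examples are due to Douady \cite{D}. Fayad \cite{F} found entire examples for every $\omega$ with entries of both signs when $d\geq4$, and for some Liouville $\omega$ when $d=3$. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved that, for $d\geq5$, locally integrable real-analytic Hamiltonians with indefinite quadratic part can be approximated by unstable ones.

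These constructions are infinite series. Each term serves one resonance, in a sequence accumulating at the equilibrium, and truncating the series destroys the mechanism. They leave open whether a non-resonant equilibrium of a \emph{polynomial} Hamiltonian can be unstable. To our knowledge no example was known, in any dimension.

The lowest dimensions raise separate questions. The case $d=3$ with Diophantine frequency and the case $d=2$ are listed as open in \cite{F}, even for analytic Hamiltonians. When $d=2$, the theorems of Arnold and Moser give stability if the Birkhoff normal form does not vanish identically on the line $\omega\cdot I=0$ \cite{M,SM}. In the remaining case R\"ussmann \cite{R} obtained a convergent normalization on the zero energy level, under the Bruno condition. This does not control the nearby levels, on which Trujillo \cite{T} produced instability in Gevrey classes. Fayad and Krikorian \cite{FK} ask whether the iso-energetic twist condition is the optimal condition for stability.

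The present work settles the problem for all Diophantine frequencies. An unstable polynomial Hamiltonian with frequency $\omega$ exists exactly when $d\geq3$ and $\omega$ has entries of both signs. In all other cases every real-analytic Hamiltonian is stable.

Our starting point is the parameter embedding of \cite{FPSS}, which has its roots in \cite{EFK15,F}. Conserved actions serve as parameters of a smaller system. One of them selects a resonance, and another makes the coupling as weak as that resonance requires. The difficulty in our setting is that a polynomial has finitely many Fourier modes, while infinitely many resonances must be active. We therefore look for polynomial families which become linear at zero coupling only after a \emph{non-polynomial} change of time or of coordinates. This change spreads a single coupling term over infinitely many modes. To reach $d=3$, we let the energy itself play the part of the coupling.

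The energy is also the parameter in our proof of stability for $d=2$. A resonant term on one energy level creates a pole in a twist coefficient, viewed as a function of the energy. So either some twist is present on all small nonzero levels, or there are no resonant terms and the levels can be linearized uniformly.

We do not treat Liouville frequencies for $d=2$, and we do not know the smallest possible degree for $d=3$ and $d=4$. Our examples are special, and give no information on Arnold's conjecture that instability is generic.

\section{Main statements}

\subsection{Setting}
We write $z=(z_1,\dots,z_d)\in\R^{2d}$, $z_j=(q_j,p_j)$, and
\[
\xi_j=\frac{q_j+ip_j}{\sqrt2}=\sqrt{I_j}\,e^{-i\theta_j},\qquad \eta_j=\frac{q_j-ip_j}{\sqrt2},\qquad I_j=\xi_j\eta_j .
\]
The Poisson bracket is $\{F,G\}=\partial_qF\cdot\partial_pG-\partial_pF\cdot\partial_qG$, and $\dot F=\{F,H\}$ along the flow $\phi^t_H$. Thus $\dot\theta=\partial_IH$ and $\dot I=-\partial_\theta H$. We consider real-analytic germs
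\begin{equation}\label{eq:H}
H(z)=\omega\cdot I+O(|z|^3).
\end{equation}
The vector $\omega$ is \emph{non-resonant} if $k\cdot\omega\neq0$ for all $k\in\Z^d\setminus\{0\}$. It is \emph{Diophantine} if moreover $|k\cdot\omega|\geq\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$, where $|k|=\sum|k_j|$.

\begin{defn}
For $0<r<R$, the \emph{escape time} is
\[
T_R(r)=\inf\{t\geq0\colon |\phi_H^t(z)|\geq R\text{ for some } z \text{ with } |z|\leq r\}.
\]
The origin is \emph{Lyapunov unstable} if there is $R>0$ such that $T_R(r)<\infty$ for all $r\in(0,R)$. Otherwise it is \emph{Lyapunov stable}.
\end{defn}

\subsection{The frequencies which allow instability}

\begin{thmx}\label{thm:A}
For a Diophantine vector $\omega\in\R^d$ the following are equivalent:
\begin{enumerate}
\item the origin is Lyapunov unstable for some polynomial Hamiltonian \eqref{eq:H};
\item the origin is Lyapunov unstable for some real-analytic Hamiltonian \eqref{eq:H};
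\item $d\geq3$ and $\omega$ has entries of both signs.
\end{enumerate}
\end{thmx}

Clearly (1) implies (2). Theorem \ref{thm:B} below shows that (3) implies (1). Theorem \ref{thm:D} and conservation of energy show that (2) implies (3).

\subsection{Explicit unstable polynomials}
In the examples we number the frequencies so that $\omega_1>0>\omega_2$, and we put
\[
\varpi=|\omega_2|/\omega_1,\qquad g(q,p)=(1-qp)^2+q^4,\qquad V(q)=\tfrac12q^2+q^3 .
\]

\begin{thmx}\label{thm:B}
Let $d\geq3$ and let $\omega$ be non-resonant, with $\omega_1>0>\omega_2$. The origin is Lyapunov unstable for the polynomial of degree $12$
\begin{equation}\label{eq:H12}
H=\bigl(\omega_1I_1+\omega_2I_2+I_2I_3\bigr)\,g(z_1)\,g(z_2)+\omega_3I_3+\sum_{j\geq4}(\omega_jI_j+I_j^2).
\end{equation}
More precisely, there is $C=C(\omega)$ such that, for every $R>0$,
\begin{itemize}
\item $T_R(r)\leq\exp(Cr^{-2}|\log r|)$ for all sufficiently small $r$;
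\item $T_R(r)\leq\exp(Cr^{-1}|\log r|)$ along a sequence $r\to0$.
\end{itemize}
\end{thmx}

For Diophantine $\omega$ this gives an equilibrium which is no more than exponentially stable, as requested in \cite{FK}. The analogue for invariant tori, with transcendental Hamiltonians, is due to Farr\'e and Fayad \cite{FF}.

The polynomial \eqref{eq:H12} has no cubic terms. Averaging its quartic terms gives the Birkhoff normal form $\omega\cdot I+I_2I_3+\sum_{j\geq4}I_j^2+O(|I|^3)$, which is iso-energetically non-degenerate. So the instability coexists with KAM tori of density one at the origin \cite{EFK13}.

With more degrees of freedom the degree can be lowered to three, which is the minimum.

\begin{thmx}\label{thm:C}
Let $\omega\in\R^d$ be non-resonant, with $\omega_1>0>\omega_2$.
\begin{enumerate}
\item If $d\geq4$, the origin is Lyapunov unstable for the quartic polynomial
\begin{equation}\label{eq:H4}
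H=\omega_1\Bigl(\tfrac12p_1^2+V(q_1)-\tfrac12(\varpi^2+I_3)p_2^2-V(q_2)\Bigr)+I_4\,q_1p_2+\sum_{j\geq3}\omega_jI_j .
\end{equation}
\item If $d\geq5$, the origin is Lyapunov unstable for the cubic polynomial
\begin{equation}\label{eq:H3}
H=\omega\cdot I+\sqrt{\omega_1}\,(I_3+I_4)\,q_1+\sqrt{|\omega_2|}\,I_3\,q_2+I_5\,q_3 .
\end{equation}
In this case $T_R(r)<\infty$ for all $0<r<R$.
\end{enumerate}
\end{thmx}

The Hamiltonian \eqref{eq:H4} takes the form \eqref{eq:H} after a linear symplectic rescaling of $(q_2,p_2)$.

\subsection{Stability in two degrees of freedom}

\begin{thmx}\label{thm:D}
If $d=2$ and $\omega$ is Diophantine, the origin is Lyapunov stable for every real-analytic Hamiltonian \eqref{eq:H}.
\end{thmx}

By \cite{T}, analyticity cannot be replaced by smoothness.

\subsection{Organization of the paper}
Section \ref{sec:embed} reduces Theorems \ref{thm:B} and \ref{thm:C} to a statement on parametric families, Theorem \ref{thm:E}. Section \ref{sec:drift} gives a criterion for drift along a resonance, and Section \ref{sec:families} checks it for each family. Section \ref{sec:two} reduces Theorem \ref{thm:D} to a linearization result, which is proved in Section \ref{sec:flat}. The appendix contains a preliminary normal form.

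\section{Proof of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:embed}

\subsection{Three parametric families}
Consider, on $\R^4$, $\R^4$ and $\R^6$ respectively,
\begin{align*}
K^{(1)}_{s}&=\bigl(\omega_1I_1+(\omega_2+s)I_2\bigr)g(z_1)g(z_2),\\
K^{(2)}_{s,\eps}&=\omega_1\bigl(\tfrac12p_1^2+V(q_1)-\tfrac12(\varpi^2+s)p_2^2-V(q_2)\bigr)+\eps q_1p_2,\\
K^{(3)}_{s,\eps}&=\omega_1I_1+\omega_2I_2+\omega_3I_3+\sqrt{\omega_1}\,(I_3+s)q_1+\sqrt{|\omega_2|}\,I_3q_2+\eps q_3 .
\end{align*}

\begin{thmx}\label{thm:E}
Let $\omega_1>0>\omega_2$, with $\varpi$ irrational.
\begin{enumerate}
\item For every $R\geq1$ there are $\delta_0,k_0>0$ with the following property. Let $0<\delta\leq\delta_0$, let $k=(k_1,k_2)$ be coprime integers with $k_2\geq k_0$ and $\varpi/2\leq k_1/k_2<\varpi$, and let $s=\omega_1(\varpi-k_1/k_2)$. Then an orbit of $K^{(1)}_s$ goes from $\{I_1+I_2\leq(1+\varpi)\delta\}$ to $\{|z|\geq R\}$ in time at most $\delta^{-9|k|}$.
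\item There is $R>0$ such that, for every $r>0$, there are $s,\eps\in(0,r)$ for which an orbit of $K^{(2)}_{s,\eps}$ goes from $\{|z|<r\}$ to $\{|z|\geq R\}$.
\item The statement in (2) holds for $K^{(3)}_{s,\eps}$, with $R$ arbitrary.
\end{enumerate}
\end{thmx}

\subsection{Proof of Theorems \ref{thm:B} and \ref{thm:C} assuming Theorem \ref{thm:E}}
The Hamiltonian \eqref{eq:H4} conserves $(s,\eps)=(I_3,I_4)$, and $(z_1,z_2)$ moves according to $K^{(2)}_{s,\eps}$. Likewise \eqref{eq:H3} conserves $(s,\eps)=(I_4,I_5)$, and $(z_1,z_2,z_3)$ moves according to $K^{(3)}_{s,\eps}$. Set the remaining variables equal to zero. The orbits of Theorem \ref{thm:E} then lift to orbits starting arbitrarily near the origin. This proves Theorem \ref{thm:C}.

The Hamiltonian \eqref{eq:H12} conserves $s=I_3$. The orbit in Theorem \ref{thm:E}(1) lifts to one starting at a point with $|z|^2\leq2(1+\varpi)\delta+2s$. Put $A=2+2\varpi+4\omega_1$.

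Given a small $r$, let $k_2$ be the power of $2$ in $[Ar^{-2},2Ar^{-2})$, let $k_1$ be the largest odd integer below $\varpi k_2$, and let $\delta=1/k_2$. Then $s\leq2\omega_1/k_2$, so $|z|\leq r$ and $T_R(r)\leq k_2^{9(1+\varpi)k_2}$. This is the first bound.

Next let $k_1/k_2<\varpi$ be a convergent of $\varpi$, and take $\delta=k_2^{-2}$ and $r=\sqrt A/k_2$. Then $s\leq\omega_1k_2^{-2}$, so $T_R(r)\leq k_2^{18(1+\varpi)k_2}$ for large $k_2$. This is the second bound. \qed

\section{Drift along a resonant segment}\label{sec:drift}

A linear Hamiltonian has no twist, so a small perturbation can carry the actions a long way in a resonant direction. This is the classical mechanism of fast drift in non-steep systems \cite{N}, also used in \cite{F}. We need a quantitative form of it.

Let $B\subset\R^{2n}$ be a closed ball centered at the origin. The norms $\|\cdot\|_{C^j}$ are taken on $B$ and are invariant under rotations. Let $f$ be a smooth function on $B$ which has \emph{the same mean $f_0$ on all tori} $\{I=\mathrm{const}\}$. Let $k\in\Z^n$ be primitive, and let $L=\nu\cdot I$ with $k\cdot\nu=0$.

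We denote by $\bar f$ the sum of the Fourier modes of $f$ lying in $\Z k\setminus\{0\}$. It is a function of $I$ and $\psi=k\cdot\theta$. Since $f_0+\bar f$ is an average of rotates of $f$, we have $\|\bar f\|_{C^2}\leq2\|f\|_{C^2}$. We use smooth decompositions
\begin{equation}\label{eq:dec}
f=f_0+\bar f+\{\chi,L\}+\varrho .
\end{equation}

\begin{lem}\label{lem:chi}
\begin{enumerate}
\item If $n=2$ and $\nu\neq0$, so that $\phi_L^t$ has a period $T$, one can take $\varrho=0$ and $\|\chi\|_{C^2}\leq T\|f\|_{C^2}$.
\item If $l\cdot\nu\neq0$ for every Fourier mode $l\notin\Z k$ of $f$, one can make $\|\varrho\|_{C^1}$ arbitrarily small.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), $f_0+\bar f$ is the time average of $f$, and we take
\[
\chi=\frac1T\int_0^Tt\,(f-f_0-\bar f)\circ\phi^t_L\,dt .
\]
In case (2), the Fourier series of $f-f_0-\bar f$ converges in $C^1$. Let $\varrho$ be a tail of this series, and divide each of the finitely many other modes by $i\,l\cdot\nu$.
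\end{proof}

Given $I^0$ and $U,m\in(0,1]$, let $D$ be the set of points whose actions are within distance $m$, in the maximum norm, of the segment $I^0+[0,U]k$. We assume that $D$ lies in the interior of $B$, that all the actions are positive on $D$, and that
\begin{equation}\label{eq:trans}
|\bar f|+|\partial_\psi\bar f|\geq2m\quad\text{on }D .
\end{equation}
Then $\bar f(I^0,\cdot)$ has zero mean and only simple zeros. We fix a zero $\psi^0$ at which $\partial_\psi\bar f<0$.

\begin{prop}\label{prop:drift}
There is $c>0$, depending only on $B$ and $\|f\|_{C^2}$, with the following property. Suppose that $\eps>0$ and
\begin{equation}\label{eq:small}
\eps\|\chi\|_{C^2}+\|\varrho\|_{C^1}\leq cm^2 .
\end{equation}
Then every orbit of $L+\eps f$ starting in $\{I=I^0,\ \psi=\psi^0\}$ reaches $\{|I-I^0-Uk|_\infty<m\}$ in time at most $1/(\eps m)$, without leaving $D$.
\end{prop}

\begin{proof}
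Let $\varphi$ be one of the functions $I_1,\dots,I_n,\bar f$. Since $\{\varphi,L\}=0$, the Jacobi identity gives $\{\{\varphi,\chi\},L\}=\{\varphi,\{\chi,L\}\}$. Hence, along the orbit,
\[
\frac d{dt}\bigl(\varphi-\eps\{\varphi,\chi\}\bigr)=\eps\{\varphi,\bar f\}+\eps\{\varphi,\varrho\}-\eps^2\{\{\varphi,\chi\},f\}.
\]
We have $\{\bar f,\bar f\}=0$ and $\{I,\bar f\}=-k\,\partial_\psi\bar f$. Put $u(t)=-\eps\int_0^t\partial_\psi\bar f$. As long as the orbit is in $D$ and $\eps t\leq1/m$, integration gives
\[
|\bar f|+|I-I^0-u(t)k|_\infty\leq\frac Cm\bigl(\eps\|\chi\|_{C^2}+\|\varrho\|_{C^1}\bigr)\leq\frac m2,
\]
provided $c$ is small. By \eqref{eq:trans}, $|\partial_\psi\bar f|\geq m$ during this time. So $\partial_\psi\bar f$ stays negative and $\dot u\geq\eps m$. The same estimate shows that the orbit cannot reach $\partial D$ while $0\leq u\leq U$. Therefore $u$ reaches $U$ by the time $U/(\eps m)$.
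\end{proof}

\section{Infinitely many active resonances: proof of Theorem \ref{thm:E}}\label{sec:families}

\subsection{The first family: a change of time}
The choice of $g$ is explained by the following identity, which says that $1/g$ is a Poisson kernel on every circle.

\begin{lem}\label{lem:poisson}
On $\R^2$ let $a=-i\xi^2/(1+iI)$. Then $|a|=I/\sqrt{1+I^2}<1$ and
\[
\frac1g=\frac{1-|a|^2}{|1-a|^2}=1+2\operatorname{Re}\sum_{j\geq1}a^j .
\]
In particular, $1/g$ has mean $1$ on every circle $\{I=\mathrm{const}\}$.
\end{lem}

\begin{proof}
We have $(1+iI)(1-a)=1+i\xi(\xi+\eta)=1-qp+iq^2$. Hence $g=(1+I^2)|1-a|^2$, while $1-|a|^2=1/(1+I^2)$.
\end{proof}

With $k$ and $s$ as in Theorem \ref{thm:E}(1), write $K^{(1)}_s=L/f$, where
\[
L=\omega_1\Bigl(I_1-\frac{k_1}{k_2}I_2\Bigr),\qquad f=\frac1{g(z_1)g(z_2)} .
\]
Then $L+\eps f=f\cdot(K^{(1)}_s+\eps)$. So on the level $K^{(1)}_s=-\eps$, the vector field of $L+\eps f$ is $f$ times that of $K^{(1)}_s$. This exchange of the energy with a coupling constant is the classical Maupertuis--Jacobi device (see \cite{HGDR}).

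By Lemma \ref{lem:poisson}, $f$ has mean $1$ on all tori. Since $k$ is primitive,
\[
\bar f=2\operatorname{Re}\frac w{1-w},\qquad \partial_\psi\bar f=4\operatorname{Im}\frac w{(1-w)^2},\qquad w=a(z_1)^{k_1}a(z_2)^{k_2}.
\]
Here we used that $w$ is a function of $I$ times $e^{-2i\psi}$. It follows that
\begin{equation}\label{eq:w}
|\bar f|+|\partial_\psi\bar f|\geq2|w|-12|w|^2\geq|w|\qquad\text{if }|w|\leq\tfrac1{20}.
\end{equation}

We take $k_0\geq R^2$ and set
\[
m=\delta^{2|k|},\qquad I^0=\Bigl(\frac{k_1}{k_2}\delta-\frac{m^3}{\omega_1},\ \delta\Bigr),\qquad U=\frac{R^2}{k_2}.
\]
For small $\delta$, the set $D$ lies in a ball $B$ which depends only on $R$ and $\omega$. Moreover $c_1\delta\leq|a(z_j)|\leq c_2$ on $D$, with $c_1>0$ and $c_2<1$ independent of $k$ and $\delta$. Hence $2m\leq|w|\leq1/20$ on $D$, if $\delta_0$ is small and $k_0$ is large. By \eqref{eq:w}, condition \eqref{eq:trans} holds.

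Choose $z^0$ with $I=I^0$ and $\psi=\psi^0$, and put $\eps=-K^{(1)}_s(z^0)=m^3/f(z^0)$. For small $\delta$ we have $m^3/2\leq\eps\leq2m^3$. The flow of $L$ has period $2\pi k_2/\omega_1$, so Lemma \ref{lem:chi}(1) gives $\varrho=0$ and $\eps\|\chi\|_{C^2}\leq C_Rk_2m^3$. Since $k_2m\to0$ as $\delta\to0$, uniformly in $k$, condition \eqref{eq:small} holds.

By Proposition \ref{prop:drift}, the orbit of $z^0$ under $L+\eps f$ reaches $\{I_2\geq R^2\}$ in time at most $2m^{-4}$. The orbit under $K^{(1)}_s$ therefore does so in time at most $2m^{-4}\sup_Bf\leq\delta^{-9|k|}$. This proves (1). \qed

\subsection{The second family: two similar oscillators}
In one degree of freedom the Birkhoff normalization converges \cite{V}. So there is a real-analytic symplectic germ $\Psi=(X,Y)$, fixing the origin, with
\[
\tfrac12Y^2+V(X)=h(I),\qquad h'(0)=1 .
\]
Let $e_1<e_2<e_3$ be the roots of $V=h(I)$, for small $I>0$. The motion is given by
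\[
X=e_3-(e_3-e_2)\operatorname{sn}^2\bigl(t\sqrt{(e_3-e_1)/2}\,\bigr),
\]
with squared modulus $(e_3-e_2)/(e_3-e_1)$. By the Fourier series of $\operatorname{sn}^2$ \cite[22.11.13]{DLMF}, the $n$-th harmonic of $X$ has amplitude
\begin{equation}\label{eq:cn}
c_n(I)=C(I)\,\frac{n\,\mathsf q^{\,n}}{1-\mathsf q^{2n}},\qquad n\geq1 .
\end{equation}
Here $C(I)>0$, and the nome $\mathsf q=\mathsf q(I)\in(0,1)$ tends to $0$ with $I$. Also $Y=h'(I)\,\partial_\theta X$ has zero mean.

Let $\lambda=k_1/k_2$ be a reduced fraction slightly larger than $\varpi$, and let $s=\lambda^2-\varpi^2$. Make the symplectic substitution
\[
z_1\mapsto\Psi(z_1),\qquad z_2\mapsto\bigl(X(\sqrt\lambda z_2),\ \lambda^{-1}Y(\sqrt\lambda z_2)\bigr).
\]
Write $\omega_1(h(I_1)-h(\lambda I_2))=u(I)L$ with $L=I_1-\lambda I_2$. Then $K^{(2)}_{s,\eps}$ becomes $u\cdot(L+\eps f)$, where
\[
f=\frac{X(z_1)\,Y(\sqrt\lambda z_2)}{\lambda\,u(I)} .
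\]
Fix a ball $B$ on which, for all $\lambda$ near $\varpi$, the substitution is uniformly bi-Lipschitz, $u>0$, and both nomes are at most $1/2$.

The function $f$ has zero mean on all tori. Let $A_j(I)$ be the amplitude of the $j$-th harmonic of $\bar f$ in $\psi$. Where $I_1I_2>0$, formula \eqref{eq:cn} gives $A_1>0$ and $A_j\leq j^32^{-(j-1)|k|}A_1$. Thus $|\bar f|+|\partial_\psi\bar f|\geq A_1/2$ once $|k|$ is large.

Take the segment from $I^0=\delta(\lambda,1)$ to $\rho(\lambda,1)$, where $\rho$ is small and fixed and $\delta>0$ is arbitrarily small. By compactness, \eqref{eq:trans} holds for some small $m$. On the curve $\{I=I^0,\ \psi=\psi^0\}$ the angle $\theta_2$ takes all values, so we can choose $z^0$ on it with $f(z^0)=0$. Then $z^0$ lies in $\{L+\eps f=0\}$ for every $\eps$, and on this level the factor $u$ only changes time. Lemma \ref{lem:chi}(1) and Proposition \ref{prop:drift}, with $\eps$ small, prove (2). \qed

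\subsection{The third family: a phase modulation}
Let $\Phi$ be the time-one map of $-(I_3+s)p_1/\sqrt{\omega_1}+I_3p_2/\sqrt{|\omega_2|}$. It is the classical counterpart of the Lang--Firsov transformation of polaron theory. It preserves $p_1,p_2,I_3$, and acts by
\[
q_1\mapsto q_1-\frac{I_3+s}{\sqrt{\omega_1}},\qquad q_2\mapsto q_2+\frac{I_3}{\sqrt{|\omega_2|}},\qquad\theta_3\mapsto\theta_3-\frac{p_1}{\sqrt{\omega_1}}+\frac{p_2}{\sqrt{|\omega_2|}} .
\]
Completing the two squares produces the terms $-\frac12(I_3+s)^2$ and $\frac12I_3^2$, whose quadratic parts in $I_3$ cancel. Hence
\[
K^{(3)}_{s,\eps}\circ\Phi=L+\eps f-\tfrac12s^2,\qquad L=\nu\cdot I,\qquad\nu=(\omega_1,\omega_2,\omega_3-s),
\]
where $f=q_3\circ\Phi$. Put $x_1=\sqrt{2I_1/\omega_1}$ and $x_2=-\sqrt{2I_2/|\omega_2|}$. In terms of Bessel functions,
\begin{align*}
f&=\sqrt{2I_3}\,\cos(\theta_3+x_1\sin\theta_1+x_2\sin\theta_2)\\
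&=\sqrt{2I_3}\sum_{n\in\Z^2}J_{n_1}(x_1)J_{n_2}(x_2)\cos(n_1\theta_1+n_2\theta_2+\theta_3).
\end{align*}
In particular $f$ has zero mean on all tori.

Let $0<\delta<1\leq R$. Since $\omega_1/\omega_2$ is negative and irrational, there are arbitrarily large positive integers $k_1,k_2$ with
\[
s:=\omega_3+k_1\omega_1+k_2\omega_2\in(0,\delta).
\]
Put $k=(k_1,k_2,1)$. Then $(n_1,n_2,1)\cdot\nu=(n_1-k_1)\omega_1+(n_2-k_2)\omega_2$, which vanishes only for $n=(k_1,k_2)$. So Lemma \ref{lem:chi}(2) applies, and
\[
\bar f=\sqrt{2I_3}\,J_{k_1}(x_1)J_{k_2}(x_2)\cos\psi .
\]

Take $I^0=(\delta,\delta,\delta)$ and $U=R^2/k_2$. On the corresponding segment, $x_1$ and $x_2$ are bounded independently of $k$. For $0<x^2<4(n+1)$ the power series of $J_n(x)$ is alternating with decreasing terms, so $J_n(x)\neq0$. Thus, for large $k$, condition \eqref{eq:trans} holds with some $m<\delta$.

Choose first $\varrho$ and then $\eps<\delta$ so that \eqref{eq:small} holds. Proposition \ref{prop:drift} gives an orbit from $\{I=I^0\}$ to $\{I_2\geq R^2,\ I_3\leq3\}$. Its image under $\Phi$ starts at distance $O(\sqrt\delta)$ from the origin and reaches distance $R-3/\sqrt{|\omega_2|}$. As $\delta$ and $R$ are arbitrary, this proves (3). \qed

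\section{Proof of Theorem \ref{thm:D}}\label{sec:two}

We may assume that $\omega_2>0>\omega_1$. We will confine the orbits of energy $E\geq0$ for all positive and negative times. Negative energies are then treated by replacing $H$ with $-H$ and exchanging the indices.

\subsection{The energy as a parameter}
Write $x=(\xi_1,\eta_1)$ and $y=(\xi_2,\eta_2)$. Let $O_x(m)$ denote a function vanishing to order $m$ on $\{x=0\}$. The following lemma is proved in Appendix \ref{sec:app}.

\begin{lem}\label{lem:prep}
In suitable real-analytic symplectic coordinates, $H=h(I_2)+\beta(I_2)I_1+O_x(3)$, with $h(0)=0$, $h'(0)=\omega_2$ and $\beta(0)=\omega_1$.
\end{lem}

Put
\[
e(E)=h^{-1}(E),\qquad\alpha(E)=-\frac{\beta(e)}{h'(e)},\qquad L_E=I_2-\alpha I_1-e,\qquad\nu=(-\alpha,1).
\]
The number $\alpha(0)>0$ is Diophantine, and $e>0$ for small $E>0$. The function $h(I_2)+\beta(I_2)I_1-E$ vanishes simply on a graph $I_2=e+\alpha I_1+O(I_1^2)$. So $H-E$ is a non-vanishing function times
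\[
F_E=L_E+O_x(3),
\]
and $F_E(z)$ is holomorphic in $(z,E)$ near the origin.

Up to parametrization, the orbits on a level depend only on the hypersurface. We may therefore replace $F_E$ by $u\cdot F_E\circ\Phi$, where $u$ does not vanish, $\Phi=\mathrm{id}+O_x(2)$ is symplectic, and both are real for real $E$. We denote this equivalence by $\sim$, and often omit the index $E$.

\subsection{The twist coefficients}
Let $P=O_x(m)$, $m\geq3$. Replacing $I_2$ by $e+\alpha I_1$ in each monomial, as often as possible, we obtain
\[
P=aL+P^\flat,\qquad a,\ P^\flat=O_x(m),
\]
where no monomial of $P^\flat$ is divisible by $I_2$. Let $S$ be the part of $P^\flat$ whose degree in $x$ lies in a given range. Write $S=[S]+\sum_{k\neq0}S_k$, where $S_k$ collects the monomials of Fourier mode $k$. The mean $[S]$ is a function of $I_1$. If
\begin{equation}\label{eq:chi}
\chi=\sum_{k\neq0}\frac{S_k}{i\,k\cdot\nu},
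\end{equation}
then $\{L,\chi\}=[S]-S$, and therefore
\begin{equation}\label{eq:step}
(1+a)^{-1}(L+P)\circ\phi^1_\chi=L+[S]+(P^\flat-S)+O_x(2m-2).
\end{equation}
If a function of $I_1$ which is $O(I_1^2)$ is added to $L+P$, it reappears on the right, up to $O_x(m+2)$. Thus, taking for $S$ the part of degree $m$, for $m=3,4,\dots$ in turn, we get for every $n$
\begin{equation}\label{eq:bl}
F_E\sim L_E+\sum_{l=2}^nb_l(E)I_1^l+O_x(2n+1).
\end{equation}

\begin{lem}\label{lem:bl}
The functions $b_l$ are meromorphic on a disc around $0$ which is independent of $l$, and they are holomorphic at $0$. If $E>0$ and $\alpha(E)$ is irrational, the numbers $b_l(E)$ depend only on the equivalence class of $F_E$. In particular, equivalent holomorphic families have the same $b_l$.
\end{lem}

\begin{proof}
We carry out the procedure on formal series in $x$, with coefficients holomorphic in $y$ on a fixed open bidisc and meromorphic in $E$ on a fixed small disc. In degree $m$ the divisors are $k_2-\alpha(E)k_1$ with $|k_1|\leq m$. None vanishes at $E=0$, and all but finitely many have modulus at least $1$ on the disc. This proves the first assertion.

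For $E>0$, the circle $\{x=0,\ I_2=e\}$ is a periodic orbit. Solve \eqref{eq:bl} for $I_2$ on the zero level, and use $\theta_2$ as time. If $\alpha(E)$ is irrational, this puts the Poincar\'e map of the orbit in Birkhoff normal form, with rotation number $-\alpha+\sum_llb_lI_1^{l-1}$. The coefficients of this normal form are symplectic invariants.
\end{proof}

The main step in the proof of Theorem \ref{thm:D} is the following.

\begin{prop}\label{prop:flat}
\begin{enumerate}
\item[(a)] If $b_l(0)=0$ for all $l$, then $F_0\sim L_0$.
\item[(b)] If $b_l\equiv0$ for all $l$, there is $E_*>0$ such that $F_E\sim L_E$ for all $E\in[0,E_*]$. The conjugacies $\Phi_E$ are holomorphic and uniformly bounded on a polydisc independent of $E$.
\end{enumerate}
\end{prop}

Part (a) is essentially the theorem of R\"ussmann \cite{R}, and our proof of (b) will give it as well. Note that (b) includes the energies at which $\alpha(E)$ is rational or Liouville.

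\subsection{Proof of Theorem \ref{thm:D} assuming Proposition \ref{prop:flat}}
We use Moser's theorem for small twist, in the following form \cite{M}, \cite[\S\S32--34]{SM}.

\begin{thm}[Moser]\label{thm:moser}
Let $w$ be real-analytic on $[1,2]$, with $w'\neq0$, and let $W$ be a complex neighborhood of $\T\times[1,2]$. There is $\sigma>0$ such that, for all $c\in\R$ and $\mu\in(0,1]$, every real-analytic exact area-preserving map
\begin{equation}\label{eq:twist}
(\theta,v)\mapsto\bigl(\theta+c+\mu w(v)+\mu\varphi_1(\theta,v),\ v+\mu\varphi_2(\theta,v)\bigr),
\end{equation}
with $\varphi_1,\varphi_2$ holomorphic and bounded by $\sigma$ on $W$, has an essential invariant curve in $\T\times(1,2)$.
\end{thm}

Let $\rho>0$ be small, and let $E\geq0$ be small in terms of $\rho$. Near the origin, the set $\{F_E=0,\ \rho\leq I_1\leq2\rho\}$ is a graph over $(\theta_1,\theta_2,I_1)$. Its return map to $\{\theta_2=0\}$ is exact area-preserving in the coordinates $\theta_1$ and $v=I_1/\rho$. An essential invariant curve of this map generates a torus which separates the level. Orbits starting near the origin then satisfy $I_1\leq2\rho$ for all times, and $I_2=O(\rho)$ because $F_E=0$. We distinguish three cases.

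\medskip
\noindent\textit{Case 1: $b_l(0)\neq0$ for some $l$.} Take the least such $l$. We may assume that $F_0=L_0+b_l(0)I_1^l+O_x(2l+1)$. The return map has the form \eqref{eq:twist}, with $\mu=\rho^{l-1}$, $w=2\pi lb_l(0)v^{l-1}$ and $\varphi_i=O(\sqrt\rho)+O_\rho(E)$. Theorem \ref{thm:moser} applies for every small $\rho$ and all $E\leq E(\rho)$. This is the case of Arnold and Moser.

\medskip
\noindent\textit{Case 2: all $b_l(0)$ vanish, but some $b_l\not\equiv0$.} Apply the equivalence of Proposition \ref{prop:flat}(a) to the whole family. We obtain
\begin{equation}\label{eq:Ej}
F_E\sim L_E+E^jP_E,\qquad P_E=O_x(3),
\end{equation}
with $j=1$. Suppose that \eqref{eq:Ej} holds for some $j\geq1$. Write $P_0=aL_0+P_0^\flat$, and define $\chi$ by \eqref{eq:chi} with $S=P_0^\flat$ and $E=0$. The series converges near the origin because $\alpha(0)$ is Diophantine. Composing with the time-one map of $E^j\chi$ and dividing by $1+E^ja$, we get
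\[
F_E\sim L_E+E^jb(I_1)+E^{j+1}O_x(3),\qquad b=[P^\flat_0]=O(I_1^2).
\]
If $b\equiv0$, we repeat with $j+1$. The process stops, since \eqref{eq:Ej} implies that every $b_l$ is $O(E^j)$.

So we may assume that $b\not\equiv0$. For small $\rho$, $b''$ has no zero in $[\rho,2\rho]$. The return map has the form \eqref{eq:twist}, with $\mu=E^j$, $w=2\pi b'(\rho v)$ and $\varphi_i=O_\rho(E)$. Theorem \ref{thm:moser} applies for $0<E\leq E(\rho)$. For $E=0$ the actions are conserved.

\medskip
\noindent\textit{Case 3: all $b_l$ vanish identically.} The maps $\Phi_E$ of Proposition \ref{prop:flat}(b) are uniformly bounded and tangent to the identity at $0$. Hence, on a ball independent of $E$, they are diffeomorphisms with $\frac12|z|\leq|\Phi_E(z)|\leq2|z|$. The flow of $L_E$ preserves $|z|$. So every orbit with $E\geq0$ starting close enough to the origin satisfies $|z(t)|\leq4|z(0)|$ for all $t$. \qed

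\section{Levels without twist: proof of Proposition \ref{prop:flat}}\label{sec:flat}

We use an order-doubling scheme in the manner of Bruno and R\"ussmann. The divisors may vanish on a dense set of energies. We show that the numerators vanish there too, and bound the quotients by the maximum principle. A related use of a complex parameter appears in \cite{PM}.

\subsection{The parameter domain}
We choose a small compact set $\Omega\subset\mathbb C$ as follows. In case (a), $\Omega=\{0\}$. In case (b) with $\alpha$ constant, $\Omega$ is a disc $\{|E|\leq E_*\}$.

Otherwise $\alpha(E)=\alpha(0)+cE^n(1+O(E))$ with $c\neq0$. Choose a small $E_*>0$ such that $\alpha(E_*)$ is Diophantine, and let $Q$ be the closed square whose diagonal joins $\alpha(0)$ to $\alpha(E_*)$. We let $\Omega$ be the image of $Q$ under the branch of $\alpha^{-1}$ which sends this diagonal to $[0,E_*]$. The distance from a real number to $\partial Q$ is at least $1/\sqrt2$ times its distance to $\{\alpha(0),\alpha(E_*)\}$.

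In all three cases there are therefore $\gamma,\tau>0$ such that
\begin{equation}\label{eq:boundary}
|k\cdot\nu(E)|\geq\gamma(1+|k_1|)^{-\tau}\qquad\text{for } E\in\partial\Omega,\ k\in\Z^2\setminus\{0\}.
\end{equation}
Zeros of $k\cdot\nu$ in $\Omega$ occur only in the last case. They are simple and lie in $(0,E_*)$. From now on, the coefficients of our series are continuous on $\Omega$ and holomorphic in its interior.

\subsection{Absence of obstructions}

\begin{lem}\label{lem:div}
Suppose that finitely many steps \eqref{eq:step} have brought $F$ to the form $L+P$ on $\Omega$, with $P=O_x(m)$. Let $S$ be the part of $P^\flat$ of degree less than $2m-2$ in $x$. Then $[S]=0$, and each $S_k$ vanishes at the zeros of $k\cdot\nu$ in $\Omega$.
\end{lem}

\begin{proof}
By \eqref{eq:step}, the coefficients of $[S]$ are the twist coefficients of $L+P$ of the corresponding degrees. In case (b), Lemma \ref{lem:bl} shows that they vanish whenever $E>0$ and $\alpha(E)$ is irrational, and hence on $\Omega$. In case (a), apply the steps already taken to the whole family $F_E$. By Lemma \ref{lem:bl} the new family has the same $b_l$, so the coefficients of $[S]$ are $b_l(0)=0$.

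For the second assertion we are in case (b), with $\alpha$ non-constant. Let $E_0\in(0,E_*)$ be such that $\alpha(E_0)$ is rational. Call $k\neq0$ \emph{resonant} if $k\cdot\nu(E_0)=0$. Suppose that $S$ has a resonant monomial which does not vanish at $E_0$, and let $j$ be the least degree in $x$ of such a monomial.

The terms of $S$ of degree less than $j$ can be removed by a step \eqref{eq:step} which is holomorphic near $E_0$. Since $j<2m-2$, this does not change the part $S^{(j)}$ of degree $j$. So we may assume that $m=j$, with $P$ holomorphic near $E_0$. For real $E$, on $\{I_2=e\}$ we can write
\[
S^{(j)}=I_1^{j/2}\sum_{k\neq0}c_k(E)e^{ik\cdot\theta},\qquad c_{-k}=\overline{c_k}.
\]
Each mode $k$ comes from a single monomial of $S^{(j)}$, and $c_k$ is its coefficient multiplied by $e(E)^{|k_2|/2}>0$. Thus $c_k(E_0)\neq0$ for some resonant $k$.

Now take $E$ real and close to $E_0$, with $\alpha(E)$ irrational. Define $\chi$ by \eqref{eq:chi}, and let $\chi^{(j)}$ be its part of degree $j$. Expanding one order further than in \eqref{eq:step} gives
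\[
(L+P)\circ\phi^1_\chi=(1+a\circ\phi^1_\chi)L+(P^\flat-S)+\tfrac12\{S^{(j)},\chi^{(j)}\}+O_x(2j-1).
\]
Hence $b_{j-1}(E)I_1^{j-1}$ is the mean, on $\{I_2=e\}$, of the part of degree $2j-2$ of the second and third terms. The second term stays bounded as $E\to E_0$. In the third, only the bracket in the variables $x$ contributes in this degree. Computing its mean, we find
\[
b_{j-1}(E)=-\frac j2\sum_{k\neq0}\frac{k_1|c_k(E)|^2}{k_2-\alpha(E)k_1}+O(1)
=\frac{j}{2(\alpha(E)-\alpha(E_0))}\sum_{k\text{ resonant}}|c_k(E)|^2+O(1).
\]
This is unbounded as $E\to E_0$, which contradicts $b_{j-1}\equiv0$.
\end{proof}

\subsection{Convergence}
For a series $G=\sum G_{\mu\mu'}x^\mu y^{\mu'}$ and a constant $\kappa\in(0,1]$, put
\[
\|G\|_r=\sum\sup_\Omega|G_{\mu\mu'}|\,(\kappa r)^{|\mu|}r^{|\mu'|}.
\]
Fix $r_0>0$ so small that $P_0=F-L$ satisfies $\|P_0\|_{r_0}\leq C\kappa^3$. Choose $\Omega$ so that $|e|\leq r_0^2/16$ on it. The constant $\kappa$ will be chosen last, with $|\alpha|\kappa^2\leq1/4$, and the constants $C$ do not depend on it.

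For $r\in[r_0/2,r_0]$ we have $\|e+\alpha I_1\|_r\leq r^2/2$. Dividing monomial by monomial, we get
\[
\|P^\flat\|_r\leq\|P\|_r,\qquad\|a\|_r\leq2r^{-2}\|P\|_r .
\]
Let $P$ and $S$ be as in Lemma \ref{lem:div}. By that lemma, the coefficients of $\chi$ have no poles in $\Omega$. The modes of $S$ satisfy $|k_1|<2m$. So the maximum principle and \eqref{eq:boundary} give
\[
\|\chi\|_r\leq Cm^\tau\|P\|_r .
\]

Let $r-2\delta\geq r_0/2$. In the Cauchy estimates, a derivative in $x$ costs $C/(\kappa\delta)$ and a derivative in $y$ costs $C/\delta$. Suppose that
\begin{equation}\label{eq:cond}
C_1m^\tau\|P\|_r\leq\kappa^2\delta^2,
\end{equation}
with $C_1$ large. Then $\|a\|_r\leq1/2$ and $\|\{P,\chi\}\|_{r-\delta/2}\leq\|P\|_r$. The usual estimate for Lie series also gives $\|G\circ\phi^t_\chi\|_{r-\delta}\leq2\|G\|_{r-\delta/2}$ for $|t|\leq1$. The step \eqref{eq:step} produces $L+P'$, where
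\[
P'=(1+a)^{-1}\Bigl(P^\flat+\int_0^1\bigl(\{P,\chi\}-S\bigr)\circ\phi^t_\chi\,dt\Bigr).
\]
Hence $\|P'\|_{r-\delta}\leq10\|P\|_r$. Since $P'=O_x(2m-2)$, it follows that
\begin{equation}\label{eq:gain}
\|P'\|_{r-2\delta}\leq10\exp(-m\delta/r_0)\,\|P\|_r .
\end{equation}

We iterate with
\[
m_n=2^n+2,\qquad\delta_n=\frac{r_0}{8(n+1)^2},\qquad r_{n+1}=r_n-2\delta_n>\frac{r_0}2 .
\]
As long as \eqref{eq:cond} holds, \eqref{eq:gain} gives
\[
\|P_n\|_{r_n}\leq C\kappa^3t_n,\qquad t_n=\prod_{i<n}10\exp\Bigl(-\frac{2^i}{8(i+1)^2}\Bigr).
\]
The series $\sum m_n^\tau\delta_n^{-2}t_n$ converges. So, if $\kappa$ is small, \eqref{eq:cond} holds at every step. In the coordinates $(x/\kappa,y)$, the $C^1$ distances from the maps $\phi^1_{\chi_n}$ to the identity are summable, and so are the norms of the $a_n$.

The compositions $\phi^1_{\chi_0}\circ\dots\circ\phi^1_{\chi_n}$ therefore converge on the polydisc of radii $(\kappa r_0/2,r_0/2)$, uniformly in $E\in\Omega$. The limit $\Phi_E=\mathrm{id}+O_x(2)$ is symplectic, and real for real $E$. It satisfies $F_E\circ\Phi_E=u_EL_E$, where $u_E$ is a convergent product of non-vanishing factors. This proves Proposition \ref{prop:flat}. \qed

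\appendix
\section{Normal form along the Lyapunov family}\label{sec:app}

We prove Lemma \ref{lem:prep}. Since $\omega_1/\omega_2\notin\Z$, Lyapunov's theorem \cite[\S\S16--17]{SM} gives an invariant real-analytic surface through the origin, tangent to the $y$-plane. This surface is symplectic, so it becomes $\{x=0\}$ in suitable analytic Darboux coordinates. By the normal form in one degree of freedom \cite{V}, we may also assume that $H(0,y)=h(I_2)$. By invariance, $H=h(I_2)+O_x(2)$.

The normal variational equation is $\dot x=A(y)x$, where $A$ is traceless and $A(0)=\operatorname{diag}(-i\omega_1,i\omega_1)$. We look for a Floquet solution $\exp(-i\beta t)\,v(y(t))$, that is, for a solution of
\begin{equation}\label{eq:floquet}
h'(I_2)\,\partial_{\theta_2}v-Av=i\beta(I_2)\,v .
\end{equation}

For $|c|<\rho^2$, represent functions on $\{\xi_2\eta_2=c\}$ as series $v_0+\sum_{n\geq1}(v_n\xi_2^n+v_{-n}\eta_2^n)$, with norm $\sum|v_n|\rho^{|n|}$. On pairs of such series, the operator $\partial_{\theta_2}-A/h'(c)$ differs from $\partial_{\theta_2}-A(0)/\omega_2$ by a bounded operator of norm $O(\rho)$, holomorphic in $c$. The unperturbed operator is diagonal. Its eigenvalue $i\omega_1/\omega_2$ is simple and isolated, because $2\omega_1/\omega_2\notin\Z$. For small $\rho$, the Riesz projection gives an eigenvalue and an eigenvector holomorphic in $c$. Substituting $c=\xi_2\eta_2$, we get a holomorphic solution of \eqref{eq:floquet} with $v(0)=(1,0)$ and $\beta(0)=\omega_1$.

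For real $y$ write $v=(v',v'')$, and let $v^*=(\overline{v''},\overline{v'})$ correspond to the conjugate solution. Put $W=\det(v,v^*)=|v'|^2-|v''|^2$, which is positive near $0$. The Wronskian $\exp(2t\operatorname{Im}\beta)\,W(y(t))$ is constant and $y(t)$ is periodic. So $\beta$ is real and $W$ depends only on $I_2$. After dividing $v$ by $\sqrt W$, the matrix $M(y)=(v,v^*)$ represents a real symplectic map of the $x$-plane, with $M(0)=\mathrm{id}$.

Let $G(x,y)$ be the quadratic form in $x$ associated with $\log M(y)$. Its time-one map is $(x,y)\mapsto(M(y)x+O_x(3),\ y+O_x(2))$. After this change of coordinates, the variational equation is $\dot x=\operatorname{diag}(-i\beta,i\beta)x$. Hence the part of $H$ which is quadratic in $x$ equals $\beta(I_2)I_1$. \qed

\begin{thebibliography}{GDFGS}

\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 22, \url{https://dlmf.nist.gov}.

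\bibitem[D]{D} R. Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[EFK13]{EFK13} L. H. Eliasson, B. Fayad, R. Krikorian, \emph{KAM-tori near an analytic elliptic fixed point}, Regul. Chaotic Dyn. 18 (2013).

\bibitem[EFK15]{EFK15} L. H. Eliasson, B. Fayad, R. Krikorian, \emph{Around the stability of KAM tori}, Duke Math. J. 164 (2015).

\bibitem[FF]{FF} G. Farr\'e, B. Fayad, \emph{Instabilities for analytic quasi-periodic invariant tori}, arXiv:1912.01575.

\bibitem[F]{F} B. Fayad, \emph{Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. 36 (2023); arXiv:1809.09059.

\bibitem[FK]{FK} B. Fayad, R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem[FPSS]{FPSS} B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, \emph{On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.

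\bibitem[GDFGS]{GDFGS} A. Giorgilli, A. Delshams, E. Fontich, L. Galgani, C. Sim\'o, \emph{Effective stability for a Hamiltonian system near an elliptic equilibrium point, with an application to the restricted three body problem}, J. Differential Equations 77 (1989).

\bibitem[HGDR]{HGDR} J. Hietarinta, B. Grammaticos, B. Dorizzi, A. Ramani, \emph{Coupling-constant metamorphosis and duality between integrable Hamiltonian systems}, Phys. Rev. Lett. 53 (1984).

\bibitem[M]{M} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962).

\bibitem[N]{N} N. N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977).

\bibitem[PM]{PM} R. P\'erez-Marco, \emph{Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. 157 (2003).

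\bibitem[R]{R} H. R\"ussmann, \emph{Convergent transformations into a normal form in analytic Hamiltonian systems with two degrees of freedom on the zero energy surface near degenerate elliptic singularities}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[SM]{SM} C. L. Siegel, J. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.

\bibitem[T]{T} F. Trujillo, \emph{Lyapunov instability in KAM stable Hamiltonians with two degrees of freedom}, J. Mod. Dyn. 19 (2023).

\bibitem[V]{V} J. Vey, \emph{Sur certains syst\`emes dynamiques s\'eparables}, Amer. J. Math. 100 (1978).

\end{thebibliography}
\end{document}
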